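\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\title{On the Tame Generators Problem for Free Associative Algebras and Weyl Algebras of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the tame generators problem for free associative algebras in four or more variables: in every such rank, and over every field, we exhibit a wild automorphism. The automorphism group is not even generated by the tame automorphisms, the automorphisms in fewer variables and finitely many further elements. We also show that in characteristic zero the $n^{\mathrm{th}}$ Weyl algebra and its Poisson counterpart have wild automorphisms for every $n\geq 2$.
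\end{abstract}

\section{Introduction}\label{intro}

Let $\Bbbk$ be a field and let $F_n$ be the free associative $\Bbbk$-algebra on $n$ generators. An \textit{elementary} automorphism of $F_n$ fixes all generators but one, and sends that one to a nonzero scalar multiple of itself plus a polynomial in the others. Products of elementary automorphisms are \textit{tame}, and all other automorphisms are \textit{wild}. In characteristic zero there is a parallel notion for the Weyl algebra $A_n$, with generators $q_i,p_i$ satisfying $[p_i,q_j]=\delta_{ij}$. Here the tame subgroup is generated by the affine automorphisms and the automorphisms $\exp\ad Q(q_1,\ldots,q_n)$, where $Q$ is a polynomial (see \cite{BK}). This article concerns two problems, which we label as Kitchin and Launois do in \cite{KL}:
\begin{description}
\item P1\,:~~Does $F_n$ have only tame automorphisms?
\item P3\,:~~Does $A_n$ have only tame automorphisms?
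\end{description}

For $n=2$ the answer to P1 is positive, by Czerniakiewicz \cite{Cz} and Makar-Limanov \cite{ML1}. After Shestakov and Umirbaev \cite{SU} had proved that Nagata's polynomial automorphism is wild, Umirbaev \cite{U1} showed that in characteristic zero the automorphism
$$(x,y,z)\mapsto\big(x+z(xz-zy),\;y+(xz-zy)z,\;z\big)$$
of Anick \cite[p.~343]{Cohn} is wild in $F_3$. Drensky and Yu \cite{DY} went on to show that its two nontrivial coordinates occur in no tame automorphism. These results are particular to three variables, since Anick's automorphism becomes tame in $F_4$ by the method of Smith \cite{Smith}. Recently Kuroda \cite{Ku} extended the Shestakov--Umirbaev theorem to characteristic at least $7$, again in three variables. Umirbaev \cite{U3} found wild automorphisms of free \textit{metabelian} associative algebras of every rank $n\geq3$, but these are wild because they do not lift to $F_n$. For $n\geq4$, P1 is recorded as open in \cite{U2}.

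We answer P1 in all remaining cases. For $n\geq 3$ put $m:=n-2$, write $F_n=\Bbbk\langle z_1,\ldots,z_m,x,y\rangle$, and set
$$a:=z_1z_2\cdots z_m,\qquad f:=xa-ay.$$
For $N\geq1$ define an endomorphism $\varphi_N$ by
\begin{equation}\label{phi}
\varphi_N(z_i)=z_i,\qquad \varphi_N(x)=x+af^N,\qquad \varphi_N(y)=y+f^Na.
\end{equation}
It fixes $f$, so it is invertible: replacing $f^N$ by $-f^N$ gives the inverse.

\begin{theorem}\label{T1}
For every field $\Bbbk$, every $n\geq3$ and every $N\geq 1$, the automorphism $\varphi_N$ of $F_n$ is wild. Moreover, no tame automorphism sends $x$ to $x+af^N$.
\end{theorem}

The failure cannot be repaired by admitting a few more generators. For $M\geq1$ let $\mathcal H_M$ be the subgroup of $\Aut F_n$ generated by
\begin{itemize}
\item the elementary automorphisms;
\item the automorphisms which fix one generator and restrict to an automorphism of the subalgebra generated by the other $n-1$;
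\item all automorphisms $\sigma$ such that $\sigma$ and $\sigma^{-1}$ have degree at most $M$.
\end{itemize}

\begin{theorem}\label{T2}
Let $\Bbbk$ be any field and let $n\geq3$. If $N>M(M-1)$, then no element of $\mathcal H_M$ sends $x$ to $x+af^N$. In particular, $\Aut F_n$ is not generated by the tame subgroup, $\Aut F_{n-1}$ and a finite set.
\end{theorem}

We turn to P3. Dixmier \cite{Dix} gave a positive answer for $n=1$. Belov-Kanel and Kontsevich \cite{BK} proved that, over $\mathbb C$, the tame subgroups of $A_n$ and of the polynomial Poisson algebra $P_n$ in $2n$ canonical variables are isomorphic. Kitchin and Launois \cite{KL} asked whether automorphisms of a new kind appear as $n$ grows. For a family of quantum analogues of $A_n$ they showed that none do: the automorphisms of a single tensor factor, permutations of the factors and rescalings by units suffice. For the Weyl algebras themselves, we show that new automorphisms appear for every $n$.

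Let $\mathcal K_n$ be the subgroup of $\Aut A_n$ generated by the affine automorphisms and all automorphisms $\sigma\otimes1$ of $A_n=A_{n-1}\otimes A_1$. For $n\geq2$ it contains the tame subgroup (see Section \ref{weyl}).

\begin{theorem}\label{T3}
Let $\Bbbk$ have characteristic zero, let $n\geq2$, and let $Q$ be a polynomial in one variable of degree at least $2$. Then
$$\exp\ad Q(q_1^2+q_2q_3\cdots q_np_1)$$
is an automorphism of $A_n$ which does not belong to $\mathcal K_n$. In particular, it is wild. The same statements hold for the Poisson algebra $P_n$.
\end{theorem}

Our proofs do not use the reduction theory of \cite{SU}. We attach to each system of generators its space of infinitesimal translations, and take their leading terms for one fixed filtration adapted to the automorphism under study. The leading terms turn out to be of just two types, and a system of generators never exhibits both. Two systems which differ by an elementary move have a translation in common, so tame automorphisms preserve the type. Our automorphisms change it.

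Passing to leading terms of locally nilpotent derivations is a technique of Makar-Limanov, see \cite{ML2,ML3}. For $F_n$ we apply it to double derivations in the sense of \cite{VdB}. The coassociativity which we exploit is that of the infinitesimal coalgebras of Joni and Rota \cite{JR} and of Voiculescu's free difference quotient \cite{Vo}. The examples themselves are modelled on those of Anick and Nagata.

\section{Preliminaries}\label{prel}

Until Section \ref{weyl} the field $\Bbbk$ is arbitrary, $n\geq3$ and $F:=F_n$. The \textit{words of} an element of a free algebra are those occurring in it with nonzero coefficient. Its \textit{leading word} is the largest of them in a fixed degree-lexicographic order. Leading words are multiplicative, and elements with distinct leading words are linearly independent.

For a $\Bbbk$-algebra $R$, let $R\langle T\rangle$ be the free product of $R$ and $\Bbbk[T]$. We identify its component of degree $d$ in $T$ with $R^{\otimes(d+1)}$. A \textit{double derivation} is a linear map $D:R\to R\otimes R=RTR$ such that $D(gh)=D(g)h+gD(h)$. Its iterates are $D^{(0)}:=\mathrm{id}$ and $D^{(d+1)}:=(1^{\otimes d}\otimes D)D^{(d)}$.

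\begin{definition}
A double derivation $D$ of $R$ is a \emph{translation} if $(D\otimes1)D=(1\otimes D)D$ and every element of $R$ is killed by some $D^{(d)}$. We then set
$$\varepsilon_D:=\sum_{d\geq0}D^{(d)}:R\to R\langle T\rangle,\qquad \nu_D(g):=\deg_T\varepsilon_D(g)\quad(g\neq0).$$
\end{definition}

The \textit{slices} of $\tau\in R\otimes R$ are the elements $(\lambda\otimes1)\tau$ and $(1\otimes\lambda)\tau$ of $R$, where $\lambda$ is a linear form on $R$.

\begin{lemma}\label{nu}
Let $R$ be a subalgebra of a free algebra and let $D$ be a translation of $R$.
\begin{enumerate}
\item[(i)] The map $\varepsilon_D$ is an algebra homomorphism and $\nu_D(gh)=\nu_D(g)+\nu_D(h)$. In particular, if $D$ kills a nonzero product, then it kills each factor.
\item[(ii)] If $h$ is a nonzero slice of $D(g)$, then $\nu_D(h)<\nu_D(g)$. In particular, $h\notin gR$ and $h\notin Rg$.
\end{enumerate}
\end{lemma}
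\begin{proof}
Induction on $d$ gives $D^{(d)}(gh)=\sum_{i+j=d}D^{(i)}(g)D^{(j)}(h)$. The algebra $R\langle T\rangle$ embeds in a free algebra, so it is a domain, and (i) follows. By coassociativity,
$$D^{(d+1)}=(1\otimes D^{(d)})D=(D^{(d)}\otimes1)D.$$
For $d=\nu_D(g)$ this shows that $D^{(d)}$ kills every slice of $D(g)$, which gives (ii).
\end{proof}

\begin{lemma}\label{subst}
Let $\ell$ be one of the generators of a free algebra $\Psi$ and let $0\neq\rho\in\Psi T\Psi$. The substitution $\ell\mapsto\ell+\rho$, fixing the other generators, sends an element of degree $j$ in $\ell$ to an element of degree $j$ in $T$.
\end{lemma}
\begin{proof}
The image has degree at most $j$ in $T$. Its component of degree $j$ is obtained by replacing $\ell$ with $\rho$ in those words $w$ which contain $j$ letters $\ell$. The leading word of the element obtained from $w$ results from replacing each $\ell$ with the leading word of $\rho$. It determines $w$, since each inserted copy is located by its letter $T$. Hence these elements are linearly independent.
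\end{proof}

By a \textit{basis} of $F$ we mean a free generating system $\mathbf u=(u_1,\ldots,u_n)$. Let $V(\mathbf u)$ be the $n$-dimensional space of double derivations $D$ of $F$ with $D(u_i)=\lambda_iT$ for scalars $\lambda_i$. On a word in $\mathbf u$, the map $D^{(d)}$ replaces $d$ of the letters $u_i$ by $\lambda_iT$ in all possible ways. Thus $D$ is a translation, and $\varepsilon_D(u_i)=u_i+\lambda_iT$. Only the scalars are killed by all of $V(\mathbf u)$.

We now construct a filtration of $F$ adapted to $\varphi_N$. Fix $N\geq1$ and let
$$\Phi:=\Bbbk\langle z_1,\ldots,z_m,t,s\rangle,\qquad X:=at,\qquad Y:=ta.$$
Denote by $G$ the subalgebra of $\Phi$ generated by $z_1,\ldots,z_m,X,Y,s$. It is spanned by words of $\Phi$, and
\begin{equation}\label{rel}
Xa=aY.
\end{equation}
Write $|w|\in\Gamma:=\mathbb Z^n$ for the multidegree of a word $w$ of $\Phi$. Consider the two weights $\omega,\omega':\Gamma\to\mathbb Z$ which take the following values on the letters:
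$$\omega:\ z_i\mapsto0,\ t\mapsto N,\ s\mapsto1;\qquad\qquad \omega':\ z_i\mapsto1,\ t\mapsto0,\ s\mapsto1.$$
We make $\Gamma$ a totally ordered group by comparing first $\omega$, then $\omega'$, and then lexicographically. For every $N\geq1$ we have
\begin{equation}\label{ineq}
|s|<|ata|\qquad\text{and}\qquad|t|<|s^N|.
\end{equation}

For a formal word $w$ in the letters $z_i,x,y,f$, let $\pi(w)\in G$ be the result of substituting $X,Y,s$ for $x,y,f$, and put $\deg w:=|\pi(w)|$. Call $w$ \textit{reduced} if it has no subword $xa$.

\begin{lemma}\label{gr}
The reduced words form a vector space basis of $F$. Define the degree of a nonzero element of $F$ as the largest degree of a reduced word occurring in it. This gives an algebra filtration, and $\pi$ identifies $\gr F$ with $G$.
\end{lemma}
\begin{proof}
The algebra $F$ has generators $z_i,x,y,f$ and the single relation $xa=ay+f$. Rewriting $xa$ as $ay+f$ lowers the number of letters $x$, and the word $xa$ does not overlap itself. The first assertion therefore follows from the diamond lemma \cite{Be}. By (\ref{rel}) and (\ref{ineq}), any word $w$ is rewritten as one reduced word with image $\pi(w)$ plus reduced words of smaller degree.

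It remains to see that $\pi$ is injective on reduced words. This is clear for words without $x$ and $y$. Otherwise $w=w'xv$ or $w=w'yv$, where $v$ is a word in the $z_i$ and $f$. The part of $\pi(w)$ after its last $t$ is $\pi(v)$ in the first case, and then it does not begin with $a$. It is $a\pi(v)$ in the second case. Thus $\pi(w)$ determines the case, $v$ and $\pi(w')$, and we conclude by induction.
\end{proof}

We write $\overline g\in G$ for the leading form of $g\in F\setminus\{0\}$. In particular, by (\ref{ineq}),
\begin{equation}\label{forms}
\overline x=X,\qquad\overline f=s,\qquad\overline{x+af^N}=as^N.
\end{equation}
Give $F\otimes F$ the tensor product filtration. For a nonzero translation $D$ of $F$ put
$$\deg D:=\max\big\{\deg D(g)-\deg g\ \big|\ g\in\{z_1,\ldots,z_m,x,y,f\},\ D(g)\neq0\big\}.$$
The Leibniz rule, applied to reduced words, shows that $D$ raises degrees by at most $\deg D$. So $D$ induces a nonzero double derivation $\overline D$ of $G$, homogeneous of degree $\deg D$. Coassociativity and the vanishing of iterates pass to the induced maps, so $\overline D$ is a translation. If $D(g)=0$, then $\overline D(\overline g)=0$.

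\section{Classification of Homogeneous Translations}\label{class}

The \textit{bidegree} of a word of $\Phi$ is the pair formed by its degrees in $t$ and in $s$. This grades $\Phi$, $G$ and their tensor squares by $\mathbb Z^2$.

\begin{theorem}\label{types}
Let $D$ be a nonzero translation of $G$ which is homogeneous of bidegree $e=(e_t,e_s)$. Then exactly one of the following holds.
\begin{description}
\item (Type $t$)~~We have $e_t=-1$ and $e_s\geq0$, and $\varepsilon_D$ is the restriction to $G$ of a substitution $t\mapsto t+\tau$ fixing $s$ and the $z_i$, where $0\neq\tau\in\Phi T\Phi$.
\item (Type $s$)~~We have $e_s=-1$ and $e_t\geq0$, and $\varepsilon_D$ is the restriction to $G$ of a substitution $s\mapsto s+\rho$ fixing $t$ and the $z_i$, where $0\neq\rho\in\Phi T\Phi$.
\end{description}
\end{theorem}

The proof occupies this section and has four steps. We write $\varepsilon:=\varepsilon_D$ and $\nu:=\nu_D$.

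\subsection{Step 1}
\textit{We show that $D$ kills $z_1,\ldots,z_m$.}\medskip

Applying $D$ to Equation (\ref{rel}) gives
\begin{equation}\label{Drel}
D(X)a+XD(a)=D(a)Y+aD(Y).
\end{equation}
By (\ref{rel}), left multiplication by $X$ induces a linear map $L_X$ on $G/aG$, and right multiplication by $Y$ induces a linear map $R_Y$ on $G/Ga$. Let $\delta$ be the image of $D(a)$ in $(G/aG)\otimes(G/Ga)$. Equation (\ref{Drel}) becomes
\begin{equation}\label{LR}
(L_X\otimes1)\delta=(1\otimes R_Y)\delta.
\end{equation}
The map $L_X$ is injective. Indeed, if $g\in G$ and $atg\in aG$, then $tg\in G$. Each word of $tg$ is then a product of the words $z_i,s,at,ta$, and the first factor must be $ta$. Hence $g\in aG$.

Grade the tensor product by the degree in $t$ of its first factor. The injective map $L_X\otimes1$ raises this degree by one, whereas $1\otimes R_Y$ preserves it. Comparing top components in (\ref{LR}) gives $\delta=0$, that is,
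$$D(a)\in aG\otimes G+G\otimes Ga.$$
If a linear form $\lambda$ vanishes on $aG$, then the slice $(\lambda\otimes1)D(a)$ lies in $Ga$, and so it is zero by Lemma \ref{nu}(ii). Hence $D(a)\in aG\otimes G$. Now every slice $(1\otimes\lambda)D(a)$ lies in $aG$, and is zero for the same reason. Thus $D(a)=0$. Since $a=z_1\cdots z_m$, Lemma \ref{nu}(i) gives $D(z_i)=0$ for all $i$.

\subsection{Step 2}
\textit{We extend $\varepsilon$ to $\Phi$, and prove the theorem when $e$ has a negative coordinate.}\medskip

Give the letter $T$ the bidegree $-e$, so that $\varepsilon$ preserves bidegrees. Call $t,s,T$ the \textit{main letters}. By Step 1 we have $\varepsilon(X)a=a\,\varepsilon(Y)$ in the free algebra $\Phi\langle T\rangle$. If $w$ is a word of $\varepsilon(X)$, then $wa$ begins with $a$. As $w$ has bidegree $(1,0)$, it contains a main letter, so $w$ itself begins with $a$. Therefore
$$\varepsilon(X)=at'\qquad\text{and}\qquad\varepsilon(Y)=t'a$$
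for some $t'\in\Phi\langle T\rangle$. Setting $\varepsilon(t):=t'$ extends $\varepsilon$ to a homomorphism $\Phi\to\Phi\langle T\rangle$. This homomorphism fixes the $z_i$, preserves bidegrees, and is the identity modulo $T$.

Suppose that $e_t<0$. The tensors $D(s)$ and $D^{(2)}(X)$ would have negative degree in $t$, so they vanish. Hence $\varepsilon(s)=s$ and $\varepsilon(t)=t+\tau$ with $\tau\in\Phi T\Phi$, and $\tau\neq0$ because $D\neq0$. As an element of $\Phi\otimes\Phi$, $\tau$ has bidegree $(1+e_t,e_s)$. Thus $e_t=-1$ and $e_s\geq0$, and $D$ has type $t$.

If $e_s<0$, then $D(X)$, $D(Y)$ and $D^{(2)}(s)$ vanish in the same way. The tensor $\rho:=D(s)$ is nonzero of bidegree $(e_t,1+e_s)$, and $D$ has type $s$.\medskip

\textit{It remains to exclude the case $e_t,e_s\geq0$, which we assume in Steps 3 and 4.}

\subsection{Step 3}
\textit{We find a nonzero homogeneous element $g$, of bidegree $(r,r')$ with $r,r'>0$, such that $\varepsilon(g)=g$.}\medskip

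Among the nonzero bihomogeneous elements of $G$ of positive degree in $t$, choose $g_1$ with $\nu(g_1)$ minimal. Suppose that $D(g_1)\neq0$, and let $w\otimes w'$ be a pair of words occurring in it. Since $e_t\geq0$, one of these words contains $t$. Taking the coefficient of the other word gives a nonzero bihomogeneous slice of positive degree in $t$. By Lemma \ref{nu}(ii) this contradicts the choice of $g_1$. So $D(g_1)=0$.

Since $e_s\geq0$, the same argument gives a nonzero bihomogeneous $g_2$ of positive degree in $s$ with $D(g_2)=0$. We take $g:=g_1g_2$.

\subsection{Step 4}
\textit{We show that $\varepsilon(g)$ involves $T$, contradicting Step 3. We view each word of $g$ as a lattice path and examine the highest point which these paths reach.}\medskip

This step concerns only $\Phi$, $\varepsilon$ and $g$, and is symmetric in $t$ and $s$. We may therefore assume that $t$ is the first main letter of some word of $g$. Write $\mathbf t:=(1,0)$ and $\mathbf s:=(0,1)$. The \textit{position} of an occurrence of a letter in a word of $\Phi\langle T\rangle$ is the bidegree of the prefix preceding it.

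Let $h(i,j):=r'i-rj$, and order the group $\mathbb Z^2$ totally by comparing first $h$ and then the first coordinate. Then $\mathbf t\succ0\succ\mathbf s$. Let $o$ be the largest bidegree of a prefix of a word of $g$. We have $h(o)\geq h(\mathbf t)>0$, so $o$ is neither $0$ nor $(r,r')$.

Call a word $w$ of $g$ \textit{extremal} if it has a prefix of bidegree $o$. There are main letters both in this prefix and after it. By maximality of $o$, the last one in the prefix is $t$ and the first one after it is $s$. So $w$ factors uniquely as
\begin{equation}\label{fact}
w=b_w\,t\,c_w\,s\,b'_w,
\end{equation}
where $b_wt$ has bidegree $o$ and $c_w$ is a word in the $z_i$. In any word of $g$, each $t$ has position $\preceq o-\mathbf t$ and each $s$ has position $\preceq o$. Equality holds only for the two displayed letters of an extremal word.

Let $\Pi_t$ and $\Pi_s$ be the finite sets of positions of the letters $T$ in the words of $\varepsilon(t)$ and of $\varepsilon(s)$ respectively. They are not both empty, since $D\neq0$. Put
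$$p:=\max\big((o-\mathbf t+\Pi_t)\cup(o+\Pi_s)\big).$$
Expand $\varepsilon(g)$ letter by letter. As $\varepsilon$ preserves bidegrees, a letter $\ell\in\{t,s\}$ at position $v$ produces letters $T$ only at positions in $v+\Pi_\ell$. Hence a letter $T$ at position $p$ can only be produced by one of the two displayed letters in (\ref{fact}).

Let $d$ be the largest number of letters $T$ at position $p-o+\mathbf t$ in a word of $\varepsilon(t)$, and let $\widehat t\neq0$ be the sum of the terms of $\varepsilon(t)$ which attain it. Define $d'$ and $\widehat s\neq0$ in the same way from $\varepsilon(s)$ and the position $p-o$. Then $d+d'\geq1$. The part of $\varepsilon(g)$ with exactly $d+d'$ letters $T$ at position $p$ is
$$\sum_{w\ \mathrm{extremal}}\lambda_w\,\varepsilon(b_w)\,\widehat t\,c_w\,\widehat s\,\varepsilon(b'_w),$$
where $\lambda_w\neq0$ is the coefficient of $w$ in $g$. This sum must vanish, because $\varepsilon(g)=g$. Let $t_0$ and $s_0$ be the nonzero components of $\widehat t$ and $\widehat s$ of least degree in $T$. Since $\varepsilon$ is the identity modulo $T$, we obtain
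\begin{equation}\label{low}
\sum_{w\ \mathrm{extremal}}\lambda_w\,b_w\,t_0\,c_w\,s_0\,b'_w=0.
\end{equation}

Let $v_t$ and $v_s$ be the leading words of $t_0$ and $s_0$. They have nonzero bidegree, so each contains a main letter. The summand of (\ref{low}) indexed by $w$ has leading word $b_wv_tc_wv_sb'_w$, and this word determines $w$. Indeed, the number of main letters in $b_w$ does not depend on $w$, which locates the first main letter of $v_t$ and hence the factor $v_t$. The next main letter after that factor locates $v_s$. So the summands of the nonempty sum (\ref{low}) are linearly independent, a contradiction.\medskip

\textit{The case $e_t,e_s\geq0$ does not occur, and Theorem \ref{types} is proved.}\qed

\section{The Tame Generators Problem for Free Algebras}\label{free}

The \textit{type} and \textit{bidegree} of a nonzero translation $D$ of $F$ are those of $\overline D$. Two bases of $F$ are \textit{$M$-close} if each member of either basis is a polynomial of degree at most $M$ in the other basis.

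\begin{lemma}\label{close}
Let $\mathbf u$ and $\mathbf u'$ be $M$-close bases, and let $D\in V(\mathbf u)$ and $D'\in V(\mathbf u')$ be nonzero and of different types. Write the bidegree of $D$ as $(-1,j)$ or $(j,-1)$. Then $j\leq M(M-1)$.
\end{lemma}
\begin{proof}
We work in $F\langle T,T'\rangle$, using $T$ for $D$ and $T'$ for $D'$. Extend $D$ to a derivation of this algebra killing $T$ and $T'$. Extend $\varepsilon_{\pm D'}$ to endomorphisms $E_\pm$ fixing $T$ and $T'$. They are given by $u_i'\mapsto u_i'\pm\lambda_iT'$, so they are mutually inverse. Hence $\Delta:=E_+DE_-$ is a derivation, and
$$\Delta(u_i')=E_+\big(D(u_i')\big).$$
The element $D(u_i')$ does not involve $T'$. It has degree at most $M-1$ in $\mathbf u$, and so degree at most $M(M-1)$ in $\mathbf u'$. By the Leibniz rule,
\begin{equation}\label{bound}
\deg_{T'}\Delta(g)\leq M(M-1)\qquad\text{for all }g\in F.
\end{equation}

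Extend the filtration to $F\langle T,T'\rangle$ by setting $\deg T:=-\deg D$ and $\deg T':=-\deg D'$. The graded algebra is $G\langle T,T'\rangle$. The maps $D$ and $E_\pm$ do not raise degrees, and they induce the maps $\overline D$ and $\overline E_\pm$ constructed in the same way from $\overline D$ and $\overline{D'}$.

Let $g:=x$ if $D$ has type $t$, and $g:=f$ if $D$ has type $s$. Since the types differ, $\overline E_-$ fixes $\overline g$. Thus the map induced by $\Delta$ sends $\overline g$ to $\overline E_+\big(\overline D(\overline g)\big)$. Now $\overline D(\overline g)$ is nonzero, and has degree $j$ in the letter moved by $\overline E_+$. By Theorem \ref{types} and Lemma \ref{subst}, applied to $\Psi=\Phi\langle T\rangle$, the element $\overline E_+\big(\overline D(\overline g)\big)$ is nonzero of degree $j$ in $T'$. It is therefore the leading form of $\Delta(g)$, and (\ref{bound}) gives the result.
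\end{proof}

\begin{proposition}\label{basistype}
For every basis $\mathbf u$ of $F$, all nonzero elements of $V(\mathbf u)$ have the same type, which we call the type of $\mathbf u$. Moreover:
\begin{enumerate}
\item[(i)] if $N>M(M-1)$, then $M$-close bases have the same type;
\item[(ii)] a basis containing $x$ has type $s$, and a basis containing $x+af^N$ has type $t$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $D\in V(\mathbf u)$ with $D(z_1)\neq0$. The weight $\omega$ vanishes on $z_1$, is nonnegative on all words, and is the first criterion in the order of $\Gamma$. So the bidegree of $D$ satisfies
\begin{equation}\label{nonneg}
Ne_t+e_s=\omega(\deg D)\geq0.
\end{equation}
Suppose that $V(\mathbf u)$ contained an element of the other type. Lemma \ref{close}, with $\mathbf u'=\mathbf u$ and $M=1$, would show that $D$ has bidegree $(-1,0)$ or $(0,-1)$. This contradicts (\ref{nonneg}), and the first assertion follows.

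For (i), suppose that $\mathbf u$ has type $t$ and is $M$-close to a basis of type $s$. For $D$ as above, (\ref{nonneg}) gives $e_s\geq N$, whereas Lemma \ref{close} gives $e_s\leq M(M-1)$. This is impossible.

For (ii), note that each member of $\mathbf u$ is killed by some nonzero $D\in V(\mathbf u)$, and recall (\ref{forms}). If $D(x)=0$, then $\overline D(X)=0$, which excludes type $t$. If $D(x+af^N)=0$, then $\overline D(as^N)=0$. In that case $\overline D(s)=0$ by Lemma \ref{nu}(i), which excludes type $s$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $\mathbf x$ be the standard basis and let $N>M(M-1)$. Take $\psi\in\Aut F$, and let $\sigma$ be one of the listed generators of $\mathcal H_M$; these form a set closed under inversion. We claim that $\mathbf u:=\psi(\mathbf x)$ and $\mathbf u':=\psi\sigma(\mathbf x)$ have the same type.

If $\sigma$ is of the first or second kind, there is an index $i$ with the following property: the elements $u_l'$ for $l\neq i$, and $u_i'-\alpha u_i$ for some $\alpha\in\Bbbk^*$, are polynomials in the $u_l$ with $l\neq i$. The translation given by $u_i\mapsto T$ and $u_l\mapsto0$ for $l\neq i$ then lies in $V(\mathbf u)\cap V(\mathbf u')$, which proves the claim. If $\sigma$ is of the third kind, the bases are $M$-close and Proposition \ref{basistype}(i) applies.

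The basis $\mathbf x$ has type $s$. By the claim, so has $\psi(\mathbf x)$ for every $\psi\in\mathcal H_M$. Such a basis cannot contain $x+af^N$, by Proposition \ref{basistype}(ii). Any finite set of automorphisms lies in some $\mathcal H_M$, so Theorem \ref{T2} follows. The case $M=1$ gives Theorem \ref{T1}.
\end{proof}

The wildness found here is invisible in the polynomial ring.

\begin{corollary}
For every field and every $n\geq3$, some wild automorphism of $F_n$ induces the identity on the abelianization of $F_n$.
\end{corollary}
\begin{proof}
On the abelianization, $\varphi_N$ fixes $x-y$ and the $z_i$, and adds $a^{N+1}(x-y)^N$ to $x$. This is a tame polynomial automorphism, so it is also induced by a tame automorphism $\sigma$ of $F_n$. Take $\sigma^{-1}\varphi_N$.
\end{proof}

\begin{remark}\label{stable}
It is essential, in Step 1 of Section \ref{class}, that $a$ involves every $z_i$. Adjoin a further generator $w$, fixed by $\varphi_N$. As in \cite{Smith}, consider the tame automorphisms $\psi:(x,y)\mapsto(x+aw,\,y+wa)$ and $\chi:w\mapsto w+f^N$. Then $\varphi_N=\psi^{-1}\chi\psi\chi^{-1}$. Thus $\varphi_N$ is wild in rank $n$ and tame in rank $n+1$.
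\end{remark}

\section{The Tame Generators Problem for Weyl Algebras}\label{weyl}

In this section $\Bbbk$ has characteristic zero and $n\geq2$. The letter $A$ denotes either $A_n$ or $P_n$, and $[\,,]$ is the commutator or the Poisson bracket accordingly. We reset the notation as follows:
$$x:=q_1,\quad y:=p_1,\quad z_i:=q_{i+1},\quad\zeta_i:=p_{i+1}\quad(1\leq i<n),$$
$$a:=z_1\cdots z_{n-1},\qquad f:=x^2+ay,\qquad\text{so that}\quad[f,x]=a.$$

We begin with two assertions from the introduction. First, $\mathcal K_n$ contains the tame subgroup. Indeed, a polynomial in $q_1,\ldots,q_n$ is a linear combination of powers of linear forms in these commuting elements. Each nonzero such form can be moved to $q_1$ by a linear symplectic automorphism, and $\exp\ad(\lambda q_1^j)\in\mathcal K_n$.

Second, $\ad Q(f)$ is locally nilpotent. It kills $f$ and the $z_i$, and sends $x$ to $aQ'(f)$. Some power of it therefore kills $ay=f-x^2$, and hence $y$. Finally, it sends each $\zeta_i$ into the subalgebra generated by $x$, $y$ and the $z_i$. So $\psi_Q:=\exp\ad Q(f)$ is an automorphism, and
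\begin{equation}\label{psiQ}
\psi_Q(x)=x+aQ'(f).
\end{equation}

Let $\mathcal N$ be the set of $u\in A\setminus\Bbbk[z_1,\ldots,z_{n-1}]$ such that $\ad u$ is locally nilpotent. We attach a type to each $u\in\mathcal N$ by taking leading terms twice.

First filter $A$ by the total degree in the $\zeta_i$, which we call the \textit{order}. The graded algebra is $R:=A_1\otimes B$, or $P_1\otimes B$ in the Poisson case. Here $A_1$ or $P_1$ is generated by $x,y$, and the commutative polynomial ring $B:=\Bbbk[z_i,\zeta_i\mid 1\leq i<n]$ is the centre of $R$ for the induced bracket. Let $u\in\mathcal N$ have order $r$ and symbol $\sigma_u\in R$. There are two cases.
\begin{enumerate}
\item[(a)] If $\sigma_u\notin B$, then $\ad u$ raises the order by at most $r$ and induces the nonzero derivation $\delta_u:=\ad\sigma_u$ of $R$. It kills $B$.
\item[(b)] If $\sigma_u\in B$, then $r\geq1$ by the definition of $\mathcal N$. Now $\ad u$ raises the order by at most $r-1$, and we let $\delta_u$ be the induced derivation of degree $r-1$. It satisfies $\delta_u(z_i)=\partial\sigma_u/\partial\zeta_i$, which is nonzero for some $i$. It is also a derivation of the bracket, so $\delta_u(B)\subseteq B$.
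\end{enumerate}

Next we filter $R$. The localization $R[a^{-1}]$ is a free $B[a^{-1}]$-module on the monomials $x^if^j$. Give $x^if^j$ the degree $i+j\sqrt2$, and give the nonzero elements of $B[a^{-1}]$ degree zero. The graded ring is the commutative polynomial ring $B[a^{-1}][\xi,\eta]$, where $\xi:=\overline x$ and $\eta:=\overline f$. The bracket lowers the sum of degrees by at least $1+\sqrt2$, and induces the $B$-bilinear Poisson bracket with $\{\eta,\xi\}=a$. Since $\sqrt2<2$, we have $\overline y=-\xi^2/a$.

The elements $x^ky^if^j$, with $k\in\{0,1\}$ and $i,j\geq0$, form a $B$-basis of $R$, because their terms of highest total degree in $x,y$ are the monomials $x^{k+2j}y^i$. In our filtration they have pairwise distinct degrees. Hence, for the induced filtration,
\begin{equation}\label{C}
C:=\gr R=\bigoplus_{i,j\geq0}B\,a^{-\lfloor i/2\rfloor}\xi^i\eta^j,
\end{equation}
and the summands are the homogeneous components of $C$. The elements of $R$ of degree at most zero are exactly those of $B$.

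As in Section \ref{prel}, this basis shows that $\delta_u$ has a finite degree, attained on one of $z_i,\zeta_i,x,y,f$. It therefore induces a nonzero homogeneous derivation $\theta_u$ of $C$. Local nilpotency and commutation survive both passages to graded algebras. Thus $\theta_u$ is locally nilpotent, and $\theta_u$ commutes with $\theta_v$ whenever $[u,v]\in\Bbbk$.

We use two standard properties of a locally nilpotent derivation $\theta$ of a commutative domain of characteristic zero (see \cite[Chapter 1]{Fr}). If $\theta$ kills a nonzero product, then it kills each factor. If $g$ divides $\theta(g)$, then $\theta(g)=0$.

\begin{lemma}\label{wtypes}
Let $u\in\mathcal N$ and let $L$ be the field of fractions of $B$. Then $\theta_u$ kills $B$, and its extension to $L[\xi,\eta]$ is either $c\,\eta^j\partial_\xi$ or $c\,\xi^i\partial_\eta$, with $c\in L^*$ and $i,j\geq0$.
\end{lemma}
\begin{proof}
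Suppose that $\theta_u$ has degree zero. By (\ref{C}) we have $\theta_u(\xi)\in B\xi$ and $\theta_u(\eta)\in B\eta$, so $\theta_u$ kills $\xi$ and $\eta$. The factorization
$$\xi^2=z_1\cdots z_{n-1}\cdot(\xi^2/a)$$
holds in $C$, so $\theta_u$ kills every $z_i$. In degree zero $\theta_u$ agrees with $\delta_u$ on $B$, and hence we are not in case (b). Thus we are in case (a), and $\theta_u$ kills $B$ as well. This gives $\theta_u=0$, a contradiction.

So the degree is nonzero. Since $\delta_u(B)\subseteq B$, it follows that $\theta_u(B)=0$, and $\theta_u$ extends to a locally nilpotent $L$-derivation of $L[\xi,\eta]$. Write its degree as $i+j\sqrt2$ with $i,j\in\mathbb Z$. Then $\theta_u(\xi)\in L\xi^{i+1}\eta^j$ and $\theta_u(\eta)\in L\xi^i\eta^{j+1}$, where a negative exponent forces the value to be zero. If $\theta_u(\xi)\neq0$, then $\xi$ does not divide it, so $i=-1$ and $\theta_u(\eta)=0$. The case $\theta_u(\eta)\neq0$ is symmetric.
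\end{proof}

We say that $u$ has \textit{type $\xi$} if $\theta_u=c\,\eta^j\partial_\xi$, and \textit{type $\eta$} otherwise. In case (a) the leading form $\overline{\sigma_u}$ has positive degree, so $\{\overline{\sigma_u},-\}$ is nonzero. Consequently
\begin{equation}\label{ham}
\theta_u=\{\overline{\sigma_u},-\}\qquad\text{and}\qquad\deg\theta_u=\deg\sigma_u-1-\sqrt2\qquad\text{in case (a).}
\end{equation}

\begin{proposition}\label{same}
If $u,v\in\mathcal N$ and $[u,v]\in\Bbbk$, then $u$ and $v$ have the same type.
\end{proposition}
\begin{proof}
Suppose that $\theta_u=c\,\eta^j\partial_\xi$ and $\theta_v=c'\xi^i\partial_\eta$. Then
$$0=[\theta_u,\theta_v]=cc'\big(i\,\xi^{i-1}\eta^j\partial_\eta-j\,\xi^i\eta^{j-1}\partial_\xi\big),$$
so $i=j=0$. Thus $\delta_u$ and $\delta_v$ have the negative degrees $-1$ and $-\sqrt2$. They therefore kill $B$, so both $u$ and $v$ fall under case (a). By (\ref{ham}), $\sigma_u$ has degree $\sqrt2$ and $\sigma_v$ has degree $1$. By (\ref{C}), $\overline{\sigma_u}=b\eta$ and $\overline{\sigma_v}=b'\xi$ with $b,b'\in B\setminus\{0\}$. The bracket $[\sigma_u,\sigma_v]$ has degree at most zero, and so
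$$[\sigma_u,\sigma_v]=\{b\eta,b'\xi\}=abb'.$$
On the other hand, $[\sigma_u,\sigma_v]$ is the class of the scalar $[u,v]$ in the component of $R$ whose order is the sum of the orders of $u$ and $v$. Hence it lies in $\Bbbk$. This is impossible, since $a$ is a nonconstant polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $W$ be the span of $1$ and the $2n$ standard generators, and let $\psi\in\Aut A$. Every element of $\psi(W)$ acts locally nilpotently, and the bracket of any two is a scalar. Of two elements with nonzero bracket, at least one lies outside $\Bbbk[z_1,\ldots,z_{n-1}]$. So $\psi(W)\cap\mathcal N$ is nonempty. By Proposition \ref{same} its elements all have one type, which we call the type of $\psi$.

If $\sigma$ is affine, then $\psi\sigma(W)=\psi(W)$. If $\sigma$ fixes $p_n$ and $q_n$, then $\psi\sigma(W)\cap\psi(W)$ contains $\psi(p_n)$ and $\psi(q_n)$, at least one of which lies in $\mathcal N$. In both cases $\psi\sigma$ has the type of $\psi$. Hence every element of $\mathcal K_n$ has the type of the identity.

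By (\ref{ham}) we have $\theta_x=-a\partial_\eta$, so the identity has type $\eta$. Let $d:=\deg Q\geq2$. As $\sqrt2>1$, the element $\psi_Q(x)$ of (\ref{psiQ}) has leading form $\lambda a\eta^{d-1}$ with $\lambda\in\Bbbk^*$. By (\ref{ham}),
$$\theta_{\psi_Q(x)}=\lambda(d-1)a^2\eta^{d-2}\partial_\xi.$$
Thus $\psi_Q$ has type $\xi$, and $\psi_Q\notin\mathcal K_n$.
\end{proof}

\begin{corollary}
For $n\geq2$, the subgroup $\mathcal K_n$ has infinite index in $\Aut A$, and hence so has the tame subgroup.
\end{corollary}
\begin{proof}
The automorphisms $\exp\ad(\lambda f^2)$, for $\lambda\in\Bbbk$, lie in distinct cosets by Theorem \ref{T3}.
\end{proof}

\section{Future directions}

Our obstruction depends on the number of variables, as Remark \ref{stable} illustrates. It therefore does not decide whether all automorphisms of $F_n$ or $A_n$ are stably tame, a possibility raised for $A_n$ in \cite{BK}.

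We have also not proved that $\Aut A_n$ fails to be generated by $\mathcal K_n$ and automorphisms of bounded degree. The missing ingredient is an analogue of (\ref{nonneg}): we do not know that each space $\psi(W)$ contains an element $u$ with $\deg\theta_u\geq0$. Finally, Section \ref{weyl} uses characteristic zero throughout, and Weyl algebras in positive characteristic would require a version of the argument for additive group actions.

\begin{thebibliography}{99}

\bibitem{BK} A. Belov-Kanel and M. Kontsevich, Automorphisms of the Weyl algebra, \textit{Lett. Math. Phys.} 74 (2005), 181--199.

\bibitem{Be} G. M. Bergman, The diamond lemma for ring theory, \textit{Adv. Math.} 29 (1978), 178--218.

\bibitem{Cohn} P. M. Cohn, \textit{Free Rings and Their Relations}, second edition, Academic Press, 1985.

\bibitem{Cz} A. J. Czerniakiewicz, Automorphisms of a free associative algebra of rank 2, I and II, \textit{Trans. Amer. Math. Soc.} 160 (1971), 393--401, and 171 (1972), 309--315.

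\bibitem{Dix} J. Dixmier, Sur les alg\`ebres de Weyl, \textit{Bull. Soc. Math. France} 96 (1968), 209--242.

\bibitem{DY} V. Drensky and J.-T. Yu, The strong Anick conjecture is true, \textit{J. Eur. Math. Soc.} 9 (2007), 659--679.

\bibitem{Fr} G. Freudenburg, \textit{Algebraic Theory of Locally Nilpotent Derivations}, Springer, 2006.

\bibitem{JR} S. A. Joni and G.-C. Rota, Coalgebras and bialgebras in combinatorics, \textit{Stud. Appl. Math.} 61 (1979), 93--139.

\bibitem{KL} A. P. Kitchin and S. Launois, On the automorphisms of quantum Weyl algebras, arXiv:1511.01775.

\bibitem{Ku} S. Kuroda, Nagata's conjecture on a polynomial automorphism in positive characteristic, arXiv:2609.14611.

\bibitem{ML1} L. Makar-Limanov, Automorphisms of a free algebra with two generators, \textit{Funct. Anal. Appl.} 4 (1970), 262--264.

\bibitem{ML2} L. Makar-Limanov, On the hypersurface $x+x^2y+z^2+t^3=0$ in $\mathbb C^4$ or a $\mathbb C^3$-like threefold which is not $\mathbb C^3$, \textit{Israel J. Math.} 96 (1996), 419--429.

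\bibitem{ML3} L. Makar-Limanov, On the group of automorphisms of a surface $x^ny=P(z)$, \textit{Israel J. Math.} 121 (2001), 113--123.

\bibitem{SU} I. P. Shestakov and U. U. Umirbaev, The tame and the wild automorphisms of polynomial rings in three variables, \textit{J. Amer. Math. Soc.} 17 (2004), 197--227.

\bibitem{Smith} M. K. Smith, Stably tame automorphisms, \textit{J. Pure Appl. Algebra} 58 (1989), 209--212.

\bibitem{U1} U. U. Umirbaev, The Anick automorphism of free associative algebras, \textit{J. Reine Angew. Math.} 605 (2007), 165--178.

\bibitem{U2} U. Umirbaev, Automorphisms of free metabelian Lie algebras, II, arXiv:2610.21954.

\bibitem{U3} U. Umirbaev, Wild automorphisms of free metabelian Lie and associative algebras, arXiv:2611.38290.

\bibitem{VdB} M. Van den Bergh, Double Poisson algebras, \textit{Trans. Amer. Math. Soc.} 360 (2008), 5711--5769.

\bibitem{Vo} D. Voiculescu, The coalgebra of the free difference quotient and free probability, \textit{Int. Math. Res. Not.} (2000), no.~2, 79--106.

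\end{thebibliography}

\end{document}
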